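\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=3pt,topsep=5pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ps}{\mathcal P}
\newcommand{\Fs}{\mathcal F}
\newcommand{\T}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
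\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}

\title{The five-dimensional division algebras over large finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Kaplansky's conjecture of 1975 on five-dimensional division algebras over large finite fields was recently refuted by Nagy and Zhou, whose examples have order $q^n$ with $q\equiv1\pmod3$ and $\gcd(n,6)=1$. We solve the classification problem behind the conjecture. We first embed their examples in a family that exists for every prime power $q\ge4$ and every $n\ge5$. It contains at least $\varphi(n)(q-2)(q-3)/2$ classes under $\F_q$-linear isotopy, and no field or generalized twisted field. We then prove that, for every prime power $q\ge139$, each five-dimensional division algebra over $\F_q$ is isotopic to a field, a generalized twisted field or a member of this family. There are exactly $2q^2-4q+1$ classes under $\F_q$-linear isotopy. In particular, Kaplansky's conjecture is true for commutative algebras.
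\end{abstract}

\section{Introduction}

Finite semifields, that is, finite division algebras that are not required to be associative, are classified up to isotopy. Their isotopy classes correspond to the isomorphism classes of semifield planes; see \cite{Knuth,LP}. In highly composite dimensions there are very many classes. K\"olsch, Santonastaso and Zhou \cite{KSZ} have recently shown that in odd characteristic, as was known in characteristic two, their number is not polynomially bounded in the order. In prime dimension examples are scarce, and the classical ones are Albert's generalized twisted fields \cite{Albert}.

Menichetti \cite{Menichetti77} proved that fields and twisted fields exhaust the three-dimensional division algebras over $\F_q$. Kaplansky \cite{Kaplansky75} conjectured the same in dimension five for large $q$, and a proof for all prime dimensions was claimed in \cite{Menichetti96}. Nagy and Zhou \cite{NZ} disproved both statements. For $q\equiv1\pmod3$ and $n\ge5$ coprime to $6$, they found $\varphi(n)$ further classes of $n$-dimensional algebras under $\F_q$-linear isotopy, where $\varphi$ is Euler's function. Their work does not cover the other base fields, and it leaves open what the correct list in dimension five is.

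In this paper we settle both points. We construct semifields of order $q^n$ for every $q\ge4$ and every $n\ge5$ (Theorem~\ref{thm:division}). Their nuclei have order $q$, and none is isotopic to a field or a generalized twisted field. They form at least $\varphi(n)(q-2)(q-3)/2$ classes under $\F_q$-linear isotopy, with equality when $3\nmid n$. The main parameter is a projective point $(a:b:c)$ with distinct nonzero coordinates in $\F_q$. The semifields of \cite{NZ} occur at the points $(1:\omega:\omega^2)$ with $\omega$ of order three.

Our main result is that in dimension five nothing else exists once $q\ge139$, in any characteristic (Theorem~\ref{thm:main}). This gives the exact number of isotopy classes. For example, there are $2p^2-4p+1$ semifield planes of order $p^5$ for every prime $p\ge139$. For $q<139$ we classify only the algebras whose three determinants are norm forms, and we do not claim a classification in higher dimensions.

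Several ingredients have antecedents. The factorization in Section~\ref{sec:construction} extends that of \cite[Theorem~3.1]{NZ}, and we find isotopisms by the method of \cite[Lemma~4.7 and Theorem~5.4]{NZ}. Our trilinear form is a difference analogue of the integral of a Wronskian, which underlies Grozman's operator \cite{Grozman}. The reduction to norm determinants over large fields is the strategy of \cite{Menichetti96}; we prove it afresh with an explicit bound. Products of the shape $xA(y)-yB(x)$ were studied by Lavrauw and Sheekey \cite{LS} in connection with the BEL-rank. We meet two Dickson matrices that agree in all principal minors except the determinant. Agreement of \emph{all} principal minors describes equality of linear sets \cite{Pepe}, a problem treated for $n=5$ in \cite{CMP}. Comparing such matrices through their cycle products is a standard idea; see \cite{Loewy}.

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:construction} contains the construction, and Section~\ref{sec:isotopy} determines its isotopisms and nuclei. In Section~\ref{sec:norm} we use a quadratic Cremona transformation to reduce the five-dimensional problem to one about principal minors. That problem is solved in Section~\ref{sec:classification}.

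\section{Preliminaries}\label{sec:prelim}

Throughout, $q=p^e$, $K=\F_q$ and $F=\F_{q^n}$. The trace and norm of $F/K$ are $\Tr$ and $\N$. Varieties are taken over an algebraic closure $\overline K$.

\subsection{Isotopisms and trilinear forms}

A \emph{division algebra} over $K$ is a nonzero finite-dimensional $K$-space with a bilinear product $*$ without zero divisors. We do not require an identity, since one can always be obtained by a $K$-linear isotopism. An \emph{isotopism} from $*$ to $*'$ is a triple of additive bijections with $\psi_1(x)*'\psi_2(y)=\psi(x*y)$. It is \emph{$K$-linear} if all three maps are.

Identify the space with $F$ and put $T(x,y,z)=\Tr(z(x*y))$. A $K$-linear isotopism is the same as an identity
\[
 T'(\psi_1x,\psi_2y,\psi_3z)=T(x,y,z)
\]
with $K$-linear bijections $\psi_i$, where $\psi_3$ is the inverse adjoint of $\psi$. Permuting the variables of $T$ preserves the division property \cite{Knuth}. The multiplicative groups of the three nuclei of an isotopic semifield are isomorphic to the three groups of autotopisms in which a specified component is the identity \cite{Knuth,MP}.

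\begin{lemma}[{\cite[Theorem~2.2]{MPIsotopy}; see \cite[Section~2.2]{NZ}}]\label{lem:semilinear}
The three maps of an isotopism between division algebras over $K$ are $K$-semilinear with a common companion automorphism.
\end{lemma}

Fields and generalized twisted fields are the isotopes of those products
\begin{equation}\label{eq:albert}
 xy-\eta x^\tau y^{\tau'}\qquad(\eta\in F,\ \tau,\tau'\in\Aut F)
\end{equation}
that have no zero divisors. We say that a division algebra is \emph{of Albert type} if it is $K$-linearly isotopic to \eqref{eq:albert} with $\tau,\tau'\in\Gal(F/K)$. This includes the field. It means that $T$ is equivalent to the trace of a sum of at most two monomials, so it is preserved by permutations of the variables.

\subsection{Split coordinates and Dickson matrices}

Fix a generator $\sigma$ of $\Gal(F/K)$. Let $X_i,Y_i,Z_i$, $i\in\ZZ/n\ZZ$, be independent variables standing for $x^{\sigma^i},y^{\sigma^i},z^{\sigma^i}$. A change of generator multiplies all indices by a unit. Let $\phi$ act on polynomials by applying $\sigma$ to the coefficients and adding one to every index. On column vectors put $(\phi v)_{i+1}=\phi(v_i)$. By Galois descent, a $\phi$-stable $F$-space is spanned by its fixed elements.

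The product $x*y$ is given by a bilinear form $f_0(X,Y)$ over $F$. Put
\[
 f_i=\phi^if_0,\qquad \Fs=\langle f_0,\ldots,f_{n-1}\rangle_F,
\]
and define three matrices of linear forms by
\[
 \sum_iZ_if_i=Z^\T L(X)Y=Z^\T R(Y)X=X^\T Q(Z)Y.
\]
Their determinants are the \emph{split determinants}. Up to constants and linear changes of coordinates, these are the determinants of the bilinear forms obtained by fixing one variable of $T$. We say that the product has \emph{norm determinants} if each of the three is a nonzero multiple of the product of its $n$ variables.

A \emph{Dickson matrix} is a matrix $A$ over $F$ with $A_{i+1,j+1}=A_{ij}^\sigma$. The $K$-linear bijections of $F$ act on split coordinates precisely by the invertible Dickson matrices. Hence passing to a basis $v,\phi v,\ldots,\phi^{n-1}v$ of $F^n$, in an input or in the output, is a $K$-linear isotopism. Likewise, any form whose $n$ conjugates span $\Fs$ defines a $K$-linear isotope of $*$.

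The \emph{support} of a product is the set of $(i,j)\in(\ZZ/n\ZZ)^2$ such that $x^{q^i}y^{q^j}$ occurs in it. An isotopism is \emph{monomial} if $\psi_k(x)=u_kx^{q^{i_k}}$ for $k=1,2,3$. It then translates the support by $(i_1-i_3,i_2-i_3)$.

\begin{lemma}[{\cite[Lemma~4.7]{NZ}}]\label{lem:monomial}
A $K$-linear isotopism between products with norm determinants is monomial.
\end{lemma}
\begin{proof}
The Dickson matrix of each $\psi_k$ preserves the product of the coordinates up to a scalar. By unique factorization it is a monomial matrix.
\end{proof}

We shall also use the formula
\begin{equation}\label{eq:cycle}
 \det\bigl(\diag(s_i)-\diag(t_i)\Pi\bigr)=\prod_is_i-\prod_it_i,
\end{equation}
valid when $\Pi$ is the permutation matrix of a single cycle.

\section{Construction}\label{sec:construction}

Let $n\ge5$, let $\sigma$ generate $\Gal(F/K)$, and let $\alpha,\beta,\gamma\in F^\times$. Put
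\[
 a=\N(\alpha),\qquad b=\N(\beta),\qquad c=\N(\gamma),\qquad\delta=\alpha\beta\gamma.
\]
For $x,y,z\in F$, define sequences indexed by $\ZZ$ by $x_0=x$, $y_0=y$, $z_0=z$ and
\[
 x_{i+1}=\alpha x_i^\sigma,\qquad y_{i+1}=\beta y_i^\sigma,\qquad z_{i+1}=\gamma z_i^\sigma.
\]
Write $W_{ij}=x_iy_j-x_jy_i$, so that $W_{i+1,j+1}=\alpha\beta W_{ij}^\sigma$. Let $\Ps_\sigma(\alpha,\beta,\gamma)$ be $F$ with the product
\begin{equation}\label{eq:product}
 x*y=\delta^{-1}W_{12}-W_{-1,1}+\delta^{\sigma^{-1}}W_{-2,-1}.
\end{equation}
Its trilinear form is
\begin{equation}\label{eq:form}
 T(x,y,z)=\Tr\det\begin{pmatrix}x_{-1}&y_{-1}&z_{-1}\\x_0&y_0&z_0\\x_1&y_1&z_1\end{pmatrix}.
\end{equation}
Indeed, the determinant is $z_{-1}W_{01}-zW_{-1,1}+z_1W_{-1,0}$, and under the trace we may apply $\sigma$ to the first term and $\sigma^{-1}$ to the last.

By \eqref{eq:form}, permuting the variables permutes $\alpha,\beta,\gamma$ and at most changes the sign of $T$. Reversing the rows gives a $K$-linear isotopy
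\begin{equation}\label{eq:reverse}
 \Ps_{\sigma^{-1}}(\alpha,\beta,\gamma)\sim\Ps_\sigma(1/\alpha^\sigma,1/\beta^\sigma,1/\gamma^\sigma).
\end{equation}

\begin{theorem}\label{thm:division}
The algebra $\Ps_\sigma(\alpha,\beta,\gamma)$ is a division algebra if and only if $a,b,c$ are pairwise distinct. Such parameters exist for every $q\ge4$.
\end{theorem}
\begin{proof}
Put
\begin{equation}\label{eq:g}
 G=x_{-1}W_{01}-\delta^{\sigma^{-1}}xW_{-2,-1}.
\end{equation}
Then $(\alpha/\gamma)G^\sigma=\delta^{-1}xW_{12}-x_1W_{-1,0}$. Since $xW_{-1,1}=x_{-1}W_{01}+x_1W_{-1,0}$, we obtain
\begin{equation}\label{eq:factor}
 x\cdot(x*y)=\frac\alpha\gamma G^\sigma-G.
\end{equation}
Suppose that $a,b,c$ are distinct, $x\ne0$ and $x*y=0$. Taking norms in $\alpha G^\sigma=\gamma G$ gives $G=0$, since $a\ne c$. The two terms of \eqref{eq:g} therefore have equal norms:
\[
 \frac1a\N(x)\N(W_{01})=\frac c{ab}\N(x)\N(W_{01}).
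\]
As $b\ne c$, we get $W_{01}=0$, that is, $\beta xy^\sigma=\alpha x^\sigma y$. Taking norms once more gives $y=0$, since $a\ne b$.

Conversely, suppose that two norms coincide. After permuting the variables, $a=b$. By Hilbert's Theorem~90 there is $y\ne0$ with $\beta y^\sigma=\alpha y$. For $x=1$ all $W_{i,i+1}$ vanish, so $G=0$ and $1*y=0$. The last assertion follows from the surjectivity of the norm.
\end{proof}

From now on, the \emph{family} consists of the $\Ps_\sigma(\alpha,\beta,\gamma)$ with $a,b,c$ distinct.

\begin{remark}
If $\omega\in K^\times$ has order three, the product of $\Ps_\sigma(1,\omega,\omega^2)$ is $\omega^2$ times the product of \cite{NZ} with parameter $w=-\omega^2$. The norms $1,\omega^n,\omega^{2n}$ are distinct exactly when $3\nmid n$.
\end{remark}

\begin{lemma}\label{lem:familydet}
For odd $n$, the members of the family have norm determinants. For every $n\ge5$, all $K$-linear isotopisms between members are monomial.
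\end{lemma}
\begin{proof}
By symmetry it suffices to treat $L(X)$ and $\psi_1$. The derivation of \eqref{eq:factor} is valid in split coordinates. It expresses $\diag(X_i)L(X)$ as the product of the matrices of three maps:
\[
 y\mapsto W_{01},\qquad W_{01}\mapsto G,\qquad G\mapsto(\alpha/\gamma)G^\sigma-G.
\]
By \eqref{eq:cycle}, the first and third have determinants $\pm(a-b)\prod X_i$ and $\pm(a/c-1)$. The second has the form $w\mapsto\mu x^{\sigma^{-1}}w-\nu xw^{\sigma^{-2}}$, where $\N(\mu)=1/a$ and $\N(\nu)=c/(ab)$ are different. Thus $\det L(X)$ is a nonzero multiple of the second determinant. For odd $n$ this is $(\N(\mu)-\N(\nu))\prod X_i$, and Lemma~\ref{lem:monomial} applies.

For even $n$, let $P_0$ and $P_1$ be the products of the variables of even and odd index. The shift by two has two cycles, and the second determinant is
\[
 (\mu_0P_1-\nu_0P_0)(\mu_1P_0-\nu_1P_1),\qquad \mu_0\mu_1=\N(\mu),\quad\nu_0\nu_1=\N(\nu).
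\]
The two factors span the pencil $\langle P_0,P_1\rangle$. By Gauss' lemma, the only reducible members of this pencil are the multiples of $P_0$ and of $P_1$. Hence $\psi_1$ preserves the pencil, and then also $P_0P_1$ up to a scalar. Its matrix is therefore monomial.
\end{proof}

\section{Structure and Isotopy of the Family}\label{sec:isotopy}

\subsection{Isotopisms between members}

Each $\tau\in\Aut F$ is an isomorphism from $\Ps_\sigma(\alpha,\beta,\gamma)$ to $\Ps_\sigma(\alpha^\tau,\beta^\tau,\gamma^\tau)$. Call an isotopism \emph{diagonal} if $\psi_1,\psi_2,\psi_3$ are multiplications by elements $u,v,w\in F^\times$.

\begin{theorem}\label{thm:isotopy}
Let $\Ps=\Ps_\sigma(\alpha,\beta,\gamma)$ and $\Ps'=\Ps_{\sigma'}(\alpha',\beta',\gamma')$ be members of the family. If they are isotopic, then $\sigma'=\sigma^{\pm1}$. For $\sigma'=\sigma$ the following hold.
\begin{enumerate}
\item Every isotopism from $\Ps$ to $\Ps'$ is some $\tau\in\Aut F$ followed by a diagonal isotopism, and then $(a':b':c')=(a^\tau:b^\tau:c^\tau)$.
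\item If $3\nmid n$ and $(a':b':c')=(a:b:c)$, there is a diagonal isotopism from $\Ps$ to $\Ps'$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:semilinear} and~\ref{lem:familydet}, an isotopism is a field automorphism followed by a monomial isotopism. For $\sigma(x)=x^{q^s}$, the support of \eqref{eq:product} is
\[
 S_s=\{\pm(s,-s),\ \pm(s,2s),\ \pm(2s,s)\}.
\]
Suppose that $S_t+(i,j)=S_s$. Since $n\ge5$, the residues $\pm s,\pm2s$ are distinct. So $\pm(s,-s)$ are the only points of $S_s$ that share each of their coordinates with another point of $S_s$. After changing the sign of $t$ if necessary, the translation sends $(t,-t)$ to $(s,-s)$ and $(-t,t)$ to $(-s,s)$. It must then send $(t,2t)$ to $(s,2s)$. The second coordinates give $j=t-s=s-t=2(s-t)$. Hence $s=t$ and $i=j=0$. This proves that $\sigma'=\sigma^{\pm1}$, and also the first assertion of (i).

Now consider the equation $T'(ux,vy,wz)=T(x,y,z)$, and put
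\[
 r_1=\frac{\alpha'u^\sigma}{\alpha u},\qquad r_2=\frac{\beta'v^\sigma}{\beta v},\qquad r_3=\frac{\gamma'w^\sigma}{\gamma w}.
\]
Comparing the six terms of \eqref{eq:form} turns it into $uvw\,r_i=r_j^{\sigma^{-1}}$ for all $i\ne j$. Equivalently,
\begin{equation}\label{eq:diagonal}
 r_1=r_2=r_3=:r,\qquad uvw\,r^{1-\sigma^{-1}}=1.
\end{equation}
Taking norms gives $a'/a=b'/b=c'/c$, which completes (i).

For (ii), choose $r$ of norm $a'/a$. Hilbert's Theorem~90 gives $u,v,w$ with $r_1=r_2=r_3=r$. For $k\in K^\times$ and $t\in F^\times$, replacing $(u,v,w)$ by $(ktu,tv,tw)$ keeps the $r_i$ equal and multiplies $uvw\,r^{1-\sigma^{-1}}$ by $kt^{\sigma+1+\sigma^{-1}}$. Moreover,
\begin{equation}\label{eq:cubic}
 t^{\sigma+1+\sigma^{-1}}\in K\quad\Longleftrightarrow\quad t^{\sigma^3}=t.
\end{equation}
For $3\nmid n$, the map $t\mapsto t^{\sigma+1+\sigma^{-1}}$ is thus injective, hence bijective, on $F^\times/K^\times$. So \eqref{eq:diagonal} can be solved.
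\end{proof}

\begin{corollary}\label{cor:familycount}
The family represents at least $\varphi(n)(q-2)(q-3)/2$ classes under $K$-linear isotopy, with equality if $3\nmid n$.
\end{corollary}
\begin{proof}
By \eqref{eq:reverse}, it suffices to take one generator from each pair $\{\sigma,\sigma^{-1}\}$. For each there are $(q-2)(q-3)$ admissible points $(a:b:c)$, and a $K$-linear $\tau$ fixes all of them.
\end{proof}

\subsection{Nuclei and comparison with twisted fields}

\begin{corollary}\label{cor:new}
A semifield isotopic to a member of the family has centre and all three nuclei of order $q$. It is not commutative, and it is not isotopic to a field or a generalized twisted field.
\end{corollary}
\begin{proof}
Put $m=\gcd(n,3)$. By \eqref{eq:diagonal}, the diagonal autotopisms are the triples $(u,k_1u,k_2u)$ with $k_1,k_2\in K^\times$ and $k_1k_2u^{\sigma+1+\sigma^{-1}}=1$. By \eqref{eq:cubic} there are $(q-1)(q^m-1)$ of them. An autotopism with an identity component is diagonal, and then $u,v,w\in K$ and $uvw=1$. Each nucleus therefore has order $q$. So has the centre, which contains a copy of $K$.

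Since $e\le q/2$ and $n/2\le q^{n-m-2}$, the whole autotopism group has order at most
\[
 en(q-1)(q^m-1)<q^{n-m}(q^m-1)<q^n-1.
\]
On the other hand, each pair $(u,v)$ with $u^{\tau-1}v^{\tau'-1}=1$ gives an autotopism of \eqref{eq:albert}. These pairs form the kernel of a homomorphism $(F^\times)^2\to F^\times$, so there are at least $q^n-1$ of them. This excludes fields and generalized twisted fields.

A commutative semifield isotopic to $\Ps_\sigma(\alpha,\beta,\gamma)$ would be an algebra over its centre. By Lemma~\ref{lem:semilinear}, we could identify that centre with $K$ so that the isotopism is $K$-linear. Then $\Ps_\sigma(\alpha,\beta,\gamma)$ would be $K$-linearly isotopic to its opposite, hence to $\Ps_\sigma(\beta,\alpha,\gamma)$. But $(a:b:c)\ne(b:a:c)$.
\end{proof}

\section{Norm Determinants and Principal Minors}\label{sec:norm}

For the rest of the paper $n=5$, and $\Ps$ is a five-dimensional division algebra over $K$.

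\subsection{Splitting of the determinants}

\begin{proposition}\label{prop:norm}
If $q\ge139$, then $\Ps$ is $K$-linearly isotopic to a product with norm determinants.
\end{proposition}
\begin{proof}
Let $D$ be one of the three determinants, written in a $K$-basis. It is a quintic form without a zero in $\PP^4(K)$. Its restriction to a $K$-rational plane is irreducible over $K$, since a factor of degree at most two would have a zero by Chevalley's theorem. Suppose that the restriction is absolutely irreducible. Its normalization is then a curve of genus at most six without rational points, and the Hasse--Weil--Serre bound \cite{Serre} gives $q+1\le6\lfloor2\sqrt q\rfloor$. This is false for $q\ge139$. So every rational plane section consists of five conjugate lines defined over $F$.

Fix a rational line $\ell$. It meets $D=0$ in five conjugate $F$-points, which are distinct because none is rational. Let $P$ represent one of them. Then $P$ is a smooth point, and its tangent hyperplane $H$ does not contain $\ell$. Let $V$ be a complement of $\ell$ in $K^5$, and let $P'$ be an $F$-vector on $\ell$ outside $H$. The vectors of $H$ are the $tP+v+\lambda(v)P'$ with $t\in\overline K$ and $v\in V\otimes\overline K$, for a linear form $\lambda$.

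For $0\ne v\in V$, the section by the plane $\langle\ell,v\rangle$ contains a line through $P$. This line lies in $H$, so it is the intersection of $H$ with the plane. Hence $D(tP+v+\lambda(v)P')=0$ for all $t$ and all $v\in V$. The degree in $v$ is less than $q$, so this is a polynomial identity. Thus $D$ has a linear factor $\xi$ over $F$.

Since $D$ has no rational zero, $\xi:K^5\to F$ is bijective. The five conjugates of $\xi$ are then independent and divide $D$. Use $\xi$ to identify the corresponding argument of $T$ with $F$, and do the same for the other two arguments.
\end{proof}

\subsection{Kernel maps}

From here until Theorem~\ref{thm:main}, $q$ is arbitrary and $\Ps$ has norm determinants. A determinant vanishes to order at least $r$ at a point of corank $r$. Therefore
\begin{equation}\label{eq:corank}
 \corank L(X)\le\#\{i:X_i=0\}
\end{equation}
at every point, and similarly for $R$ and $Q$.

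In particular, $L$ has generic corank one on $H_i=\{X_i=0\}$. By unique factorization,
\[
 \adj L(X)\equiv m_0\,u_0v_0^\T\pmod{X_0},
\]
where $m_0$ is a form and $u_0,v_0$ are homogeneous vectors over $F[X_1,\ldots,X_4]$, each with coprime entries. They span the generic right and left kernels on $H_0$. Let $d,d'$ be their degrees, so that $\deg m_0+d+d'=4$. Applying $\phi^i$ gives $m_i,u_i,v_i$ on $H_i$. Interchanging $y$ and $z$ interchanges $u_i$ and $v_i$.

\begin{lemma}\label{lem:degrees}
We have $d,d'\le2$. Up to a scalar, $m_0$ is one of $1$, $X_1X_4$, $X_2X_3$ and $X_1X_2X_3X_4$. Moreover, $X_j\mid m_0$ if and only if $L$ has generic corank two on $H_0\cap H_j$.
\end{lemma}
\begin{proof}
Jacobi's formula for $\partial\det L/\partial X_0$ shows that $m_0\mid X_1X_2X_3X_4$. As $u_0$ and $v_0$ have coprime entries, $X_j\mid m_0$ exactly when $\adj L$ vanishes on $H_0\cap H_j$. Applying $\phi^{-j}$ shows that this condition is unchanged by $j\mapsto-j$. This proves the assertions about $m_0$.

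Consider $\Sigma=\{f_0=\dots=f_4=0\}\subset\PP^4\times\PP^4$. The points $X$ with exactly $r$ zero coordinates form a set of dimension $4-r$, and by \eqref{eq:corank} the fibres of $\Sigma$ over them have dimension at most $r-1$. So $\Sigma$ is a complete intersection of dimension three. Its class is $(\zeta_1+\zeta_2)^5$, where $\zeta_1,\zeta_2$ are the two hyperplane classes.

The closures of the graphs of the maps $u_i:H_i\dashrightarrow\PP^4$ are five distinct components of $\Sigma$. Each has intersection number $d$ with $\zeta_1^2\zeta_2$, because a general line in $H_i$ avoids the common zeros of the entries of $u_i$. Other components contribute nonnegatively. Hence
\[
 5d\le(\zeta_1+\zeta_2)^5\zeta_1^2\zeta_2=10.
\]
The same argument applies to $d'$.
\end{proof}

\begin{lemma}\label{lem:albert}
If $(d,d')\ne(2,2)$, then $\Ps$ is of Albert type.
\end{lemma}
\begin{proof}
Since $d+d'$ is even, either one degree is zero or $d=d'=1$. We claim that, possibly after interchanging $y$ and $z$, there are $p_0,r_0\in F^5$ and $\lambda\in F$ with
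\begin{equation}\label{eq:twoterm}
 L(X)p_0=X_0r_0-\lambda X_1r_{-1},
\end{equation}
and that $u_0$ takes its values in the span of the $p_i$. Here $p_i=\phi^ip_0$ and $r_i=\phi^ir_0$. If $d=0$, take $p_0=u_0$ and $\lambda=0$.

Let $d=d'=1$, and choose $\sigma$ so that $m_0=X_2X_3$. On $H_0\cap H_1$ we have $X_2X_3u_0v_0^\T=X_3X_4u_1v_1^\T$. So $X_4$ divides the restriction of $u_0$ or of $v_0$, and we may assume the former. Then $u_0=X_4p_0+X_1p'$ with independent constant vectors $p_0,p'$. From $Lu_0\equiv0\pmod{X_0}$ we obtain constant vectors $r_0,r'$ with
\[
 L(X)p_0=X_0r_0+X_1r',\qquad L(X)p'\equiv-X_4r'\pmod{X_0}.
\]
Applying $\phi^{-1}$ to the first equation gives $L(X)p_{-1}\equiv X_4r_{-1}\pmod{X_0}$. Thus $p'$ and $p_{-1}$ both lie in the kernel on $H_0\cap H_4$, where the generic corank is one. It follows that $p'=\lambda p_{-1}$ and $r'=-\lambda r_{-1}$ for some $\lambda$. This proves the claim.

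A linear form that kills all the $p_i$ kills the columns of $\adj L$ modulo every $X_i$. These columns have degree four, so it kills them identically, and is therefore zero. Hence the $p_i$ form a basis. So do the $r_i$, by the conjugates of \eqref{eq:twoterm}. In these bases the product is $xy-\lambda^\sigma x^{\sigma^2}y^\sigma$.
\end{proof}

\begin{lemma}\label{lem:cremona}
Suppose that $\Ps$ is not of Albert type. After replacing $y$ by a conjugate, $u_0$ is a birational map from $\{X_0=0\}$ to $\{Y_0=0\}$, given by coprime quadrics. Moreover, $\Fs$ contains a nonzero form in the ideal $(X_0,Y_0)$.
\end{lemma}
\begin{proof}
Lemmas~\ref{lem:degrees} and~\ref{lem:albert} apply to every ordering of the three variables. Thus $d=2$, and $R(Y)$ has generic corank one on every coordinate plane of $\PP^4$.

Let $I$ be the closure of the image of $u_0$, and put $k=\dim I$, so that $1\le k\le3$. The fibre over a general $Y\in I$ has dimension $3-k$ and lies in the projectivized kernel of $R(Y)$. Hence $\corank R(Y)\ge4-k$. By \eqref{eq:corank}, $I$ is a coordinate subspace, and by the preceding paragraph $k\ne2$. If $k=1$, then $u_0$ has just two nonzero entries, which are coprime quadrics. They satisfy no nontrivial relation with linear coefficients, so two columns of $L$ vanish on $H_0$. This contradicts \eqref{eq:corank}. Thus $I$ is a coordinate hyperplane, which we relabel as $Y_0=0$. The kernel of $R(Y)$ on $I$ gives a rational inverse of $u_0$.

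Let $U$ be the four-dimensional $\overline K$-space spanned by the entries of $u_0$, and let $S_1$ be the space of linear forms on $H_0$. We claim that
\begin{equation}\label{eq:twelve}
 \dim S_1U\ge12.
\end{equation}
A general member of $U$ is irreducible. Indeed, $u_0$ is an isomorphism between dense open sets, on which this member corresponds to a plane, and it has no component in the complement because $U$ has no common factor. The reducible members of $\PP(U)$ thus form a set of dimension at most two. Consequently a general $\ell\in S_1$ divides no nonzero member of $U$, and the restriction $\overline U$ of $U$ to $\ell=0$ has dimension four.

Take a second general form $\ell'$. The line $\ell=\ell'=0$ avoids the base locus of $U$. So $U$ restricted to this line contains two coprime quadrics, and $S_1U$ restricts onto the four-dimensional space of binary cubics. The kernels of the successive restrictions of $S_1U$ to the plane and to the line contain $\ell U$ and $\ell'\overline U$, respectively. This proves \eqref{eq:twelve}.

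The bilinear forms in $X_1,\ldots,X_4$ and $Y_1,\ldots,Y_4$ that vanish on the graph of $u_0$ constitute the kernel of $S_1\otimes U\to S_1U$. Its dimension is at most $16-12=4$. The five forms $f_i$ are therefore linearly dependent modulo $(X_0,Y_0)$, over $\overline K$ and hence over $F$.
\end{proof}

\subsection{A pair of Dickson matrices}

For $\theta\in\{0,1\}$, put $\Lambda=F[\eps]/(\eps^2-\theta\eps)$. The elements of $F\subset\Lambda$ are called \emph{scalars}.

\begin{proposition}\label{prop:minors}
Suppose that $\Ps$ is not of Albert type, and use the coordinates of Lemma~\ref{lem:cremona}. There are $\theta\in\{0,1\}$ and Dickson matrices $A,E$ with zero diagonal such that, with $B=A+\theta E$, the following hold.
\begin{enumerate}
\item The space $\Fs$ is spanned by the forms
\[
 g_i=X_i(AY)_i-Y_i(B^\T X)_i\quad(i\in\ZZ/5\ZZ),\qquad h=X^\T EY.
\]
If $\theta=1$, the $g_i$ form a basis.
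\item Every proper principal minor of $M=A+\eps E$ is a scalar, and $\det M$ is not.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $0\ne g_0=\sum z_jf_j$ in $(X_0,Y_0)$ and put $g_i=\phi^ig_0$. These forms have the shape in (i) for some Dickson matrices $A,B$, and $\sum g_i=X^\T(A-B)Y$. If they are independent, set $\theta=1$ and $E=B-A$.

Suppose that they are dependent. The form $g_0$ has rank at most two, so at most two $z_j$ are nonzero, by \eqref{eq:corank} for $Q$. Dependence requires exactly two, say $z_j$ and $z_{j+t}$. In a relation $\sum c_ig_i=0$, each $c_i$ then determines $c_{i+t}$. So the relations form a $\phi$-stable line, spanned by a vector $(c_0^{\sigma^i})_i$. After replacing $g_0$ by $c_0g_0$, the only relation is $\sum g_i=0$, and $B=A$. Set $\theta=0$, and complete $g_1,\ldots,g_4$ to a basis of $\Fs$ by a $\phi$-fixed form $h=X^\T EY$. Then $E$ is a Dickson matrix.

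In neither case is $B$ diagonal. For $\theta=0$ this would give $g_0=0$. For $\theta=1$ it would give $X_0\mid g_0$, making $\Ps$ an isotope of the field.

Put $\Delta=\diag(t_0,\ldots,t_4)$, $P_A=\det(A-\Delta)$ and $P_B=\det(B-\Delta)$. We show that $P_B$ is absolutely irreducible. It has degree one in each $t_i$, so its irreducible factors partition the five variables. The partition is invariant under the cyclic shift, since $B$ is a Dickson matrix. If $P_B$ were reducible, it would therefore equal $\prod(B_{ii}-t_i)$, and all principal minors of the off-diagonal part of $B$ would vanish. But the directed graph of nonzero entries of that part contains a cycle, and a shortest cycle gives a nonzero principal minor.

Let $t$ be a general point of $P_B=0$. The diagonal entries of $\adj(B-\Delta)$ are nonzero polynomials of degree four, so they do not vanish at $t$. Thus $\adj(B-\Delta)=\chi\xi^\T$ at $t$, where $\xi^\T(B-\Delta)=0$ and all $\xi_i$ are nonzero. At $X=\xi$ we have
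\[
 g_i=\xi_i\bigl((A-\Delta)Y\bigr)_i.
\]
The coefficient matrix in $Y$ of any fixed basis of $\Fs$ has determinant $\lambda\prod X_i$, with a constant $\lambda\ne0$. For $\theta=1$, the basis $g_0,\ldots,g_4$ gives $P_A(t)=\lambda$. For $\theta=0$, use the basis $h,g_1,\ldots,g_4$ and expand along the first row. This gives
\[
 \lambda\prod_i\xi_i=\xi_1\xi_2\xi_3\xi_4\sum_j(\xi^\T E)_j\,\chi_j\xi_0,
\]
so that $\tr(E\adj(A-\Delta))=\xi^\T E\chi=\lambda$.

Hence $P_B$ divides $P_A-P_B-\lambda$ if $\theta=1$, and divides $\tr(E\adj(A-\Delta))-\lambda$ if $\theta=0$. These polynomials have degree at most four, so they vanish. In both cases
\[
 \det(M-\Delta)=P_A\pm\eps\lambda.
\]
Comparing coefficients proves (ii). In particular, $E$ has zero diagonal. Subtracting the common diagonal from $A$ and $B$ leaves the $g_i$ unchanged and only translates $t$ in the last identity, so we may take it to be zero.
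\end{proof}

\section{Classification in Dimension Five}\label{sec:classification}

In the next two subsections $\Ps$ is not of Albert type, and we keep the notation of Proposition~\ref{prop:minors}. The specializations $\eps\mapsto0$ and $\eps\mapsto\theta$ send $M$ to $A$ and $B$. The \emph{weight} of a directed cycle is
\[
 [i_1i_2\ldots i_k]=M_{i_1i_2}M_{i_2i_3}\cdots M_{i_ki_1}.
\]
For $S\subseteq\ZZ/5\ZZ$, let $C(S)$ be the sum of the weights of the directed cycles with vertex set $S$. The principal minor on $S$ is $\pm C(S)$ plus a polynomial in the sums for smaller sets. By induction,
\begin{equation}\label{eq:sums}
 C(S)\text{ is a scalar for }|S|\le4,\qquad C(\ZZ/5\ZZ)\text{ is not.}
\end{equation}
Translating all indices by one applies $\sigma$, extended to $\Lambda$ by fixing $\eps$. So every statement below also holds for its translates.

Put $w_{ij}=A_{ij}X_iY_j-B_{ji}X_jY_i$, so that $g_i=\sum_{j\ne i}w_{ij}$. Since $[ij]$ is a scalar, $A_{ij}A_{ji}=B_{ij}B_{ji}$. When this product is nonzero, the ratios $r_{ij}=B_{ij}/A_{ij}$ satisfy
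\begin{equation}\label{eq:w}
 r_{ij}r_{ji}=1,\qquad w_{ji}=-r_{ij}w_{ij}.
\end{equation}

\subsection{Matrices with a zero off-diagonal entry}

\begin{lemma}\label{lem:dense}
All off-diagonal entries of $M$ are units of $\Lambda$.
\end{lemma}
\begin{proof}
Let $J_A=\{j:A_{0j}\ne0\}$, and define $J_B$ likewise. For either matrix, with corresponding set $J$, we have $C(\{0,1\})\ne0$ exactly when $\{1,4\}\subseteq J$, and $C(\{0,2\})\ne0$ exactly when $\{2,3\}\subseteq J$. If $|J|\le3$, at most one orientation of each triangle has nonzero weight. In that case $C(\{0,1,2\})\ne0$ exactly when $J$ contains $\{1,3\}$ or $\{2,4\}$, and $C(\{0,1,3\})\ne0$ exactly when $J$ contains $\{1,2\}$ or $\{3,4\}$.

These four sums agree for $A$ and $B$. It follows that either $|J_A|,|J_B|\le1$, or $J_B=\pm J_A$. It remains to exclude $|J_A|\le3$. Up to the choice of $\sigma$ there are four cases.

\emph{Case 1: $|J_A|\le1$.} If $\theta=1$, then $g_0$ has at most two terms and $\Ps$ is of Albert type. If $\theta=0$, then $A\ne0$ and we may assume $J_A=\{1\}$. Now $g_4\equiv-A_{34}X_3Y_4$ modulo $(X_0,Y_0)$. By Lemma~\ref{lem:cremona}, this does not vanish on the graph of $u_0$, a contradiction.

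\emph{Case 2: $J_A=J_B=\{1,4\}$.} On the graph of $u_0$ we have $w_{10}=0$. By \eqref{eq:w}, the equations $g_1=g_2=g_3=0$ give $w_{12}=w_{23}=w_{34}=0$ in turn. The four quotients $Y_i/X_i$ are then constant multiples of one another. So $u_0$ is linear, contrary to $d=2$.

In the two remaining cases we use only \eqref{eq:sums}. We may assume that $M_{0j}$ is a unit for $j\in J_A$ and is zero otherwise. For $\theta=1$ this is achieved by transposing $B$ if necessary, which changes no $C(S)$. For $\theta=0$ and $0\ne j\notin J_A$, we have $-j\in J_A$ in both cases. Then $[0j]=\eps E_{0j}A_{j0}$ is a scalar only if $E_{0j}=0$.

\emph{Case 3: $J_A=\{1,2\}$.} The cycles $[013]$ and $[0123]$ are the only nonzero ones on their vertex sets, so they are nonzero scalars. The only nonzero five-cycles are $[01234]$ and $[02413]$. The identities
\[
 [013][124][230]=[0123][02413],\qquad \prod_i[i,i+1,i+3]=[01234][02413]^2
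\]
show that both are scalars. This contradicts \eqref{eq:sums}.

\emph{Case 4: $J_A=\{1,2,4\}$.} Now $[01]$, $[021]$ and $[013]$ are nonzero scalars. In $\Lambda^\times/F^\times$, the first two give $M_{i+1,i}=M_{i,i+1}^{-1}$ and $M_{i,i+2}=M_{i,i+1}M_{i+1,i+2}$. In this group every nonzero cycle weight is therefore a power of $[01234]$, and $[01234]=[013]=1$. This again contradicts \eqref{eq:sums}.
\end{proof}

\subsection{Recovering the family}

Let a bar denote the $F$-automorphism of $\Lambda$ with $\bar\eps=\theta-\eps$. For $s\in\Lambda$, both $s+\bar s$ and $s\bar s$ are scalars. Let $s,s'$ be the weights of the two orientations of a triangle. Call the triangle \emph{flat} if $s,s'$ are scalars, and \emph{balanced} if $s'=\bar s$. The ten triangles form two orbits under translation, represented by $\{0,1,2\}$ and $\{0,1,3\}$. Replacing $\sigma$ by $\sigma^2$ interchanges the orbits.

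\begin{lemma}\label{lem:cut}
For a suitable choice of $\sigma$, the triangle $\{0,1,2\}$ is balanced, the triangle $\{0,1,3\}$ is flat, and
\begin{equation}\label{eq:cut}
 A_{10}A_{23}=A_{13}A_{20}.
\end{equation}
\end{lemma}
\begin{proof}
For any triangle, $s+s'$ is a scalar by \eqref{eq:sums}. So is $ss'$, which is a product of three two-cycles. If $s$ is not a scalar, it satisfies only one monic quadratic equation over $F$, whence $s'=\bar s$. Thus every triangle is flat or balanced.

Every five-cycle can be written as
\[
 [ijklm]=\frac{[ijk][ikl][ilm]}{[ik][il]}.
\]
If all triangles were flat, every five-cycle would be a scalar. If all were balanced, every five-cycle would be conjugate to its reverse, and the sum of the two would be a scalar. Both contradict \eqref{eq:sums}. We can therefore choose $\sigma$ so that $\{0,1,2\}$ is balanced but not flat, and $\{0,1,3\}$ is flat but not balanced.

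In $\{1,2,3,4\}$, the triangles $\{1,2,3\}$ and $\{2,3,4\}$ are balanced, while $\{1,2,4\}$ and $\{1,3,4\}$ are flat. We have
\[
 [1243]=\frac{[124][143]}{[14]}=\frac{[123][243]}{[23]}.
\]
The first expression shows that this weight is a scalar, and the second that it is conjugate to its reverse $[1342]=[134][142]/[14]$. So the two are equal, which gives
\[
 \frac{[143]}{[134]}=\frac{[142]}{[124]}=:\mu.
\]
Here $\mu\in F$, and $\mu\ne1$ because these triangles are not balanced.

Put $s=[123]$, so that $[132]=\bar s$. The other four cycles on $\{1,2,3,4\}$ have the sum
\[
 [1234]+[1423]+[1432]+[1324]
 =s\left(\frac{[134]}{[13]}+\frac{[142]}{[12]}\right)
 +\bar s\left(\frac{[143]}{[13]}+\frac{[124]}{[12]}\right).
\]
This sum is a scalar, as are $s+\bar s$ and the two coefficients in parentheses. Since $s$ is not a scalar, the coefficients are equal. Cancelling $1-\mu$ gives $[134]/[13]=[124]/[12]$, that is, $M_{21}M_{34}=M_{24}M_{31}$. Translate by $-1$ and put $\eps=0$ to obtain \eqref{eq:cut}.
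\end{proof}

\begin{proposition}\label{prop:identify}
The algebra $\Ps$ is $K$-linearly isotopic to a member of the family.
\end{proposition}
\begin{proof}
Choose $\sigma$ as in Lemma~\ref{lem:cut}, and put
\[
 f=w_{02}+w_{04}-r_{20}w_{23}.
\]
We first show that the conjugates of $f$ span $\Fs$. We have $\phi^3f=w_{30}+w_{32}-r_{03}w_{01}$, so \eqref{eq:w} gives
\[
 f-r_{30}\,\phi^3f=g_0+(r_{23}r_{30}-r_{20})w_{23}.
\]
The triangle $\{0,2,3\}$ is flat, so $r_{02}r_{23}r_{30}=1$ and the last term vanishes. Hence the span of the $\phi^if$ contains all the $g_i$. For $\theta=1$ it therefore contains $\Fs$.

For $\theta=0$ we must also obtain $h$. Put $\kappa_{ij}=E_{ij}/A_{ij}$. The weight of a cycle is a scalar exactly when the $\kappa_{ij}$ sum to zero along it. Thus
\[
 \kappa_{ji}=-\kappa_{ij},\qquad \kappa_{j+1,j+3}+\kappa_{j+3,j}=\kappa_{j+1,j}.
\]
Here $w_{ji}=-w_{ij}$ and $\phi^if=w_{i,i+2}+w_{i,i-1}+w_{i+3,i+2}$. Consequently
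\[
 \sum_i\kappa_{i,i+2}\,\phi^if=\sum_i\kappa_{i,i+2}w_{i,i+2}+\sum_j\kappa_{j+1,j}w_{j+1,j}=h.
\]
In both cases the span of the five forms $\phi^if$ contains the five-dimensional space $\Fs$, and hence equals it. So $f$ defines a $K$-linear isotope of $\Ps$.

Next put $\rho_{ij}=B_{ji}/A_{ij}$. Then $\rho_{ij}\rho_{ji}=1$ and $w_{ij}=A_{ij}(X_iY_j-\rho_{ij}X_jY_i)$. Since $\{0,1,2\}$ is balanced, $B_{02}B_{21}B_{10}=A_{01}A_{12}A_{20}$, which says that $\rho_{02}=\rho_{01}\rho_{12}$. Define
\[
 \alpha=\rho_{01},\qquad\beta=1,\qquad\delta=A_{04}/A_{02},\qquad\gamma=\delta/\alpha.
\]
For these parameters, the expressions $W_{ij}$ of Section~\ref{sec:construction} satisfy, in split coordinates,
\[
 w_{02}=A_{02}W_{02},\qquad w_{04}=-A_{04}W_{-1,0},\qquad \rho_{02}w_{23}=A_{23}W_{23}.
\]
As $r_{20}/\rho_{02}=A_{02}/A_{20}$, we find
\[
 -\frac f{A_{02}}=\frac{A_{23}}{A_{20}}W_{23}-W_{02}+\delta W_{-1,0}.
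\]
By \eqref{eq:cut}, $A_{23}/A_{20}=A_{13}/A_{10}=1/\delta^\sigma$. The right-hand side is therefore $\alpha(x*y)^\sigma$, where $*$ is the product \eqref{eq:product}. Hence $\Ps$ is $K$-linearly isotopic to $\Ps_\sigma(\alpha,1,\gamma)$. The three norms are distinct by Theorem~\ref{thm:division}.
\end{proof}

\subsection{The solution of Kaplansky's problem}

\begin{theorem}\label{thm:main}
Let $q\ge139$ be a prime power. Every five-dimensional division algebra over $K=\F_q$ is $K$-linearly isotopic to an algebra of exactly one of the following three kinds:
\begin{enumerate}
\item the field $\F_{q^5}$;
\item a generalized twisted field $xy-\eta x^{q^i}y^{q^j}$, where $0,i,j$ are distinct modulo $5$ and $\N(\eta)\ne0,1$;
\item an algebra $\Ps_\sigma(\alpha,\beta,\gamma)$, where $\alpha,\beta,\gamma$ have distinct nonzero norms.
\end{enumerate}
For algebras with norm determinants the same holds for every $q$.
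\end{theorem}
\begin{proof}
By Proposition~\ref{prop:norm} we may assume norm determinants. An algebra that is not of Albert type is of kind (iii), by Proposition~\ref{prop:identify}. Corollary~\ref{cor:new} separates this kind from the other two.

Consider a product $xy-\eta x^{q^i}y^{q^j}$ without zero divisors. If $\eta=0$ or two of $0,i,j$ coincide, it is the field product composed with a linear map in one input or in the output. Otherwise \eqref{eq:cycle} shows that each split determinant is $1-\N(\eta)$ times the product of the variables, so $\N(\eta)\ne1$. Lemma~\ref{lem:monomial} and the sizes of the supports separate (ii) from (i).
\end{proof}

\begin{corollary}\label{cor:count}
For $q=p^e\ge139$, the five-dimensional division algebras over $\F_q$ form exactly $2q^2-4q+1$ classes under $\F_q$-linear isotopy, and exactly
\[
 \frac1e\sum_{k\mid e}\varphi(e/k)\bigl(2p^{2k}-4p^k+1\bigr)
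\]
classes under isotopy.
\end{corollary}
\begin{proof}
Isotopy of twisted fields is classical \cite{AlbertIsotopy}; we derive the case needed here from Lemma~\ref{lem:monomial}. In kind (ii), the support $\{(0,0),(i,j)\}$ up to translation determines the pair $\pm(i,j)$, and there are six such pairs. Substituting $x^{q^{-i}},y^{q^{-j}}$ for $x,y$ and rescaling replaces $(i,j,\eta)$ by $(-i,-j,\eta^{-1})$. For fixed $(i,j)$, no nonzero translation preserves the support. Monomial isotopisms then replace $\eta$ precisely by the elements $\eta^\tau u^{q^i-1}v^{q^j-1}$ with $\tau\in\Gal(F/K)$, that is, by all elements of the same norm. Kind (ii) thus has $6(q-2)$ classes. With Corollary~\ref{cor:familycount}, the total is
\[
 1+6(q-2)+2(q-2)(q-3)=2q^2-4q+1.
\]

By Lemma~\ref{lem:semilinear}, the isotopy classes are the orbits of $\Aut K$ on these classes. This group fixes $(i,j)$ and $\sigma$, and acts naturally on $\N(\eta)$ and $(a:b:c)$. An automorphism with fixed field $\F_{p^k}$ therefore fixes $2p^{2k}-4p^k+1$ classes. Burnside's lemma gives the second formula.
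\end{proof}

\begin{corollary}\label{cor:commutative}
Let $q\ge139$. A commutative five-dimensional division algebra over $\F_q$ is isotopic to the field or, for odd $q$, to one of the twisted fields $x^qy+xy^q$ and $x^{q^2}y+xy^{q^2}$.
\end{corollary}
\begin{proof}
The $K$-linear class of such an algebra coincides with that of its opposite. This excludes kind (iii), as in the proof of Corollary~\ref{cor:new}. In kind (ii), the opposite of $(i,j,\eta)$ is $(j,i,\eta)$. By the preceding proof, the two are in the same class only if $j=-i$ and $\N(\eta)=\N(\eta)^{-1}$. Then $q$ is odd and $\N(\eta)=-1$. This leaves two classes, represented by the stated products.
\end{proof}

\begin{remark}
Some lower bound on $q$ is necessary in Theorem~\ref{thm:main}. For $q=2$ the list contains only the field, whereas proper semifields of order $32$ exist \cite{KnuthBinary}. The value $139$ enters only through Proposition~\ref{prop:norm}, and we do not claim that it is optimal.
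\end{remark}

\end{document}
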